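# Serre–Tate linear subvarieties are special

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the theorem of Serre and Tate, the moduli space of principally polarized abelian varieties is a formal torus near each ordinary point. Bertapelle and Mazzari extended this to 1-motives. We prove Chai's Tate-linear conjecture: a subvariety in characteristic $p$ that is a subtorus in these coordinates is a component of the reduction of a Shimura subvariety. The proof works in every dimension, for every $p$, and for 1-motives. We deduce an Ax–Lindemann theorem modulo $p$. Using work of Jiang and D'Addezio, we also deduce, for odd $p$, a geometric André–Oort theorem modulo $p$ and the characteristic $p$ Mumford–Tate conjecture for all ordinary abelian fourfolds.

## 1. Introduction

Fix a prime $p$. Put $\mathbb F=\overline{\mathbb F}_p$ and $W=W(\mathbb F)\subset\mathbb C_p$, and fix an isomorphism $\mathbb C\cong\mathbb C_p$. Let $\mathcal A$ be the moduli scheme over $\mathbb Z_{(p)}$ of principally polarized abelian varieties of dimension $g$, with full level structure of some level $\ge3$ prime to $p$. Let $\mathcal A^{\rm ord}\subset\mathcal A_{\mathbb F}$ be the ordinary locus.

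Subvarieties are closed, reduced and irreducible. A *branch* of a variety $Z$ at $x$ is an irreducible component of the formal completion $Z^{/x}$. The *reduction* of a subvariety of $\mathcal A_{\overline{\mathbb Q}}$ is the special fibre of its Zariski closure at the chosen place above $p$. A subvariety of $\mathcal A^{\rm ord}$ is *special* if it is an irreducible component of the ordinary part of the reduction of a special (Shimura) subvariety of $\mathcal A_{\overline{\mathbb Q}}$.

For $x\in\mathcal A^{\rm ord}(\mathbb F)$, the completion $\mathcal A_W^{/x}$ is canonically a formal torus [Ka]. Bertapelle and Mazzari [BM] proved the corresponding statement for 1-motives. A basic question about these coordinates is which algebraic subvarieties are linear in them.

### Previous results

In characteristic zero the answer is known. Noot [No, Theorem 3.7] proved that the branches of the integral model of a special subvariety at an ordinary point are torsion translates of formal subtori. Moonen [Mo, Theorem 4.5] proved the converse.

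By Noot's theorem, every branch of a special subvariety of $\mathcal A^{\rm ord}$ is a formal subtorus. In 2003 Chai conjectured the converse [Ch1, Conjecture 7.2]. This is the *Tate-linear conjecture*; see also [J2, Conjecture 1.4]. Chai showed that linearity at one point propagates, and he studied the case of Hilbert modular varieties. The strongest results we know of are due to Jiang:

* The conjecture holds inside products of GSpin Shimura varieties [J1].
* It holds for proper Tate-linear subvarieties with unramified $p$-adic monodromy [J2, Theorem 1.15].
* It follows from a characteristic $p$ Mumford–Tate conjecture, of which several cases are known [J2, Theorems 1.7 and 1.10].

Grammatica [Gr] has extended the propagation of linearity to non-ordinary central leaves.

### New results

**Theorem A (Tate-linear conjecture).** *Let $Z\subset\mathcal A^{\rm ord}$ be a subvariety. Suppose that one branch $\mathcal T$ of $Z$ at one point $x$ is a formal subtorus of $\mathcal A_{\mathbb F}^{/x}$. Then $Z$ is special.*

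*More precisely, let $\mathcal T_W\subset\mathcal A_W^{/x}$ be the subtorus lifting $\mathcal T$. Its torsion points are Zariski dense in a special subvariety $\tilde Z\subset\mathcal A_{\overline{\mathbb Q}}$ of dimension $\dim Z$, and $Z$ is a component of the ordinary part of the reduction of $\tilde Z$.*

*The same statements hold for the moduli spaces of 1-motives defined in §4.*

There is no hypothesis on $p$, on properness, on singularities or on monodromy.

**Theorem B (Ax–Lindemann modulo $p$).** *Let $\mathcal T\subset\mathcal A_{\mathbb F}^{/x}$ be any formal subtorus. Its Zariski closure $Z$ in $\mathcal A^{\rm ord}$ is special, and $\mathcal T$ lies in a branch of $Z$ that is a formal subtorus.*

Let $f$ be a map from a smooth geometrically connected variety over a finite field to the ordinary locus. Let $G_{\rm B}(f)$ be the generic Mumford–Tate group of a minimal special subvariety whose reduction contains the image of $f$. The *characteristic $p$ Mumford–Tate conjecture* [J2, Conjecture 1.2] says that the connected $\ell$-adic and overconvergent crystalline monodromy groups of $f$ are $G_{\rm B}(f)_{\mathbb Q_\ell}$ and $G_{\rm B}(f)_{\mathbb Q_p}$.

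**Corollary C.** *Let $p>2$. This conjecture holds for the smooth locus of every $Z\subset\mathcal A^{\rm ord}$ as in Theorem A. If $g=4$, it holds for every $f$.*

For fourfolds of Mumford type it was known under an unramifiedness hypothesis [J2, Theorem 1.14].

**Theorem D (geometric André–Oort modulo $p$).** *Let $p>2$ and let $X\subset\mathcal A^{\rm ord}$ be a subvariety.*

1. *For each $e$, the set $X_e\subset X(\mathbb F)$ of points lying on a special subvariety of dimension $\ge e$ contained in $X$ is Zariski closed.*
2. *If $X_1$ is dense, then $X$ is an almost product of a positive-dimensional special subvariety and another variety, in the following sense. There are special subvarieties $Z_1,Z_2,Z_3\subset\mathcal A^{\rm ord}$ with $\dim Z_1>0$, and a special subvariety $\Sigma\subset Z_1\times Z_2\times Z_3$ that is dominant and generically finite over both $Z_1\times Z_2$ and $Z_3$. There are also subvarieties $X'\subset Z_2$ and $\Sigma'\subset\Sigma$ such that $\Sigma'$ is dominant and generically finite over both $Z_1\times X'$ and $X$.*

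With this meaning of "almost product", part 2 is Jiang's conjecture [J2, Conjecture 1.6]. It was known for $g\le5$ and wherever the Mumford–Tate conjecture above was known.

Only Corollary C and part 2 of Theorem D depend on the preprints [J1, J2]. We do not prove the characteristic $p$ Mumford–Tate conjecture in general, and we do not treat non-ordinary central leaves.

### Method

The known approach is to extend the canonical formal lift of $Z$ across the non-ordinary locus and the boundary, and then apply GAGA. We avoid this extension by a transcendence argument.

The Frobenius lift forces the $p$-adic digits of the canonical lift to have linearly growing degrees. This lets us construct a polynomial of small height that is divisible on $\mathcal T_W$ by a large power $p^m$. The torsion points of $\mathcal T_W$ are CM points of very small height, so the product formula forces the polynomial to vanish at very many of them. After dividing by $p^m$ and reducing modulo $p$, we contradict Bézout's theorem on $Z$.

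The shape of the argument comes from Mahler's method and the proof of the Mahler–Manin conjecture [BDGP]. The growth condition is that of overconvergent Witt vectors [DLZ].

## 2. An algebraization criterion

Let $S$ be a flat, finitely generated $\mathbb Z_{(p)}$-algebra. Its henselization $S^h$ along $p$ is the filtered colimit of the étale $S$-algebras $S'$ with $S'/p=S/p$.

Let $d\ge1$, $B=W[[T_1,\dots,T_d]]$ and $\bar B=B/p$. Let $\phi$ be the continuous Frobenius lift on $B$ with $\phi(1+T_i)=(1+T_i)^p$. Let $\iota:S\to B$ be a ring homomorphism. It extends uniquely to $S^h$.

For $r\ge1$, let $\Xi_r$ be the set of $\mathbb C_p$-points of $\operatorname{Spec}S$ obtained from $\iota$ by specializing the $1+T_i$ to $p^r$-th roots of unity. We write $h$ for the absolute logarithmic Weil height.

**Theorem 2.1.** *Assume the following.*

* **(H1)** *There are a smooth, geometrically connected affine variety $Y=\operatorname{Spec}R$ over $\mathbb F_q$, a point $y\in Y(\mathbb F_q)$, and an identification $\bar B=\hat{\mathcal O}_{Y_{\mathbb F},y}$, such that the image of $S$ in $\bar B$ lies in $R$.*
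* **(H2)** *There is a Frobenius lift $\Phi:S^h\to S^h$ with $\iota\Phi=\phi\iota$.*
* **(H3)** *Each $\Xi_r$ consists of $\overline{\mathbb Q}$-points and is stable under $\operatorname{Gal}(\overline{\mathbb Q}/L)$, for a number field $L$ independent of $r$.*
* **(H4)** *For each $s\in S$, we have $h(s(\xi))=O(r)$ uniformly for $\xi\in\Xi_r$.*

*Then any $d+1$ elements of $\iota(S)$ are algebraically dependent over $\mathbb Q$.*

### Degrees

Choose a normal projective compactification $\bar Y$ of $Y$ and a very ample effective divisor $D$ with support $\bar Y\setminus Y$. Let $P$ be the perfection of $R$. For $0\ne a\in P$, put
$$\deg a=\inf\{e\ge0:\operatorname{div}(a)+eD\ge0\},$$
where $\operatorname{div}(a)=p^{-n}\operatorname{div}(a^{p^n})$ for large $n$. Put $\deg0=0$. Then
$$\deg(a+b)\le\max(\deg a,\deg b),\qquad\deg ab\le\deg a+\deg b,\qquad\deg a^p=p\deg a.$$

There is a constant $c_0$ such that, for all $e\ge1$,
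$$\#\{a\in R:\deg a\le e\}\le\exp(c_0e^d),\tag{1}$$
$$\operatorname{ord}_y a\le c_0e\quad\text{if }0\ne a\in R\text{ and }\deg a\le e.\tag{2}$$
It suffices to check these for integers $e$. Then (1) follows from $\dim H^0(\bar Y,eD)=O(e^d)$. For (2), the multiplicity at $y$ of the effective divisor $\operatorname{div}(a)+eD$ is at most its projective degree $eD^d$.

### Digits of the canonical lift

We use the Dieudonné–Cartier lemma. If $Q$ is a $p$-torsion-free ring with a Frobenius lift and $P'$ is a perfect $\mathbb F_p$-algebra, then every homomorphism $Q\to P'$ has a unique Frobenius-equivariant lift $Q\to W(P')$. Applying this to $S^h\to S/p\to P$ gives
$$\tau:S^h\to W(P),\qquad\tau\Phi=\varphi\tau,$$
where $\varphi$ is the Witt vector Frobenius.

Every element of $W(P)$ is uniquely of the form $\sum_{n\ge0}p^n[a_n]$. We call $a_n$ its $n$-th *digit*. For a constant $c>0$ to be chosen below, and for $t\ge0$, put
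$$\mathcal W_t=\Big\{\sum p^n[a_n]:\ \deg a_n\le t+cn\text{ for all }n\Big\}.$$

By homogeneity of the Witt addition law, the $n$-th digit of a sum or difference is a sum of monomials of total degree one in the digits of index $\le n$, with non-negative exponents in $\mathbb Z[1/p]$. Hence $\mathcal W_t$ is an additive subgroup. It is $p$-adically closed. Expanding products therefore gives $\mathcal W_t\mathcal W_{t'}\subset\mathcal W_{t+t'}$. Directly from the definition,
$$\mathbb Z_p\subset\mathcal W_0,\qquad p\,\mathcal W_c\subset\mathcal W_0,\qquad\varphi^{-1}(\mathcal W_{pt})\subset\mathcal W_t.$$

**Lemma 2.2.** *For a suitable $c$, every element of $\tau(S)$ lies in some $\mathcal W_t$.*

*Proof.* Choose generators $z_i$ of $S$ and write $\Phi(z_i)=z_i^p+p\delta_i$. The $\delta_i$ come from an étale $S$-algebra $S'$ with $S'=S+pS'$. This algebra is generated over $S$ by finitely many elements $w_j\in pS'$. So there are polynomials $D_i,Q_j$ over $\mathbb Z_{(p)}$ with $\delta_i=D_i(z,w)$ and $w_j=pQ_j(z,w)$. The elements $\alpha_i=\tau(z_i)$ and $\beta_j=\tau(w_j)$ then satisfy
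$$\varphi(\alpha_i)=\alpha_i^p+pD_i(\alpha,\beta),\qquad\beta_j=pQ_j(\alpha,\beta).$$

Let $e\ge1$ bound the degrees of the polynomials $D_i,Q_j$. Let $b\ge1$ bound the degrees of the zeroth digits of the $\alpha_i$. Take $c=eb$.

We show by induction that all $\alpha_i,\beta_j$ lie in $\mathcal W_b+p^nW(P)$. This holds for $n=1$. Assume it for $n$, and choose $\alpha_i',\beta_j'\in\mathcal W_b$ congruent to $\alpha_i,\beta_j$ modulo $p^n$. Then, modulo $p^{n+1}$,
$$\beta_j\equiv pQ_j(\alpha',\beta')\in p\,\mathcal W_{eb}\subset\mathcal W_0,$$
$$\varphi(\alpha_i)\equiv(\alpha_i')^p+pD_i(\alpha',\beta')\in\mathcal W_{pb}.$$
Applying $\varphi^{-1}$ to the second line completes the induction. Thus $\alpha_i\in\mathcal W_b$, and the lemma follows. ∎

Fix such a $c$. Digits lie only in the perfection $P$, where (1) fails. The next lemma shows that the leading digit lies in $R$.

**Lemma 2.3.** *Let $s\in S$ with $\tau(s)\in\mathcal W_t$. Suppose that $\iota(s)=p^m\beta$ with $\beta\in B$. Then the reduction $\bar\beta\in\bar B$ lies in $R$, and $\deg\bar\beta\le t+cm$.*

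*Proof.* Let $P'\supset P$ be the perfection of $\bar B$, and let $j:B\to W(P')$ be the Frobenius-equivariant lift of $B\to P'$. By (H2) and uniqueness, $j\iota=\tau$. So $\tau(s)=p^mj(\beta)$, and the $m$-th digit of $\tau(s)$ is $\bar\beta$. Hence $\bar\beta\in P\cap\bar B$ and $\deg\bar\beta\le t+cm$.

It remains to see that $P\cap\bar B=R$. Suppose that $a\in R$ is a $p$-th power in $\bar B$. Then $da$ vanishes in $\Omega^1_R\otimes_R\bar B$, so $da=0$. As $R$ is smooth over a perfect field, $a$ is a $p$-th power in $R$. Therefore $b\in\bar B$ and $b^{p^n}\in R$ imply $b\in R$, by induction on $n$. ∎

### Proof of Theorem 2.1

Let $f=(f_0,\dots,f_d)\in S^{d+1}$, and suppose that the $\iota(f_i)$ are algebraically independent. Let $k$ be a large integer. The positive constants $c_1,c_2,\dots$ below are independent of $k$, $m$ and $r$.

Let $\mathcal E_k$ be the group of polynomials in $\mathbb Z[X_0,\dots,X_d]$ of degree $\le k$. By Lemmas 2.2 and 2.3,
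$$F\in\mathcal E_k,\quad\iota F(f)=p^m\beta\quad\Longrightarrow\quad\bar\beta\in R,\quad\deg\bar\beta\le c_1(k+m).\tag{3}$$

*Step 1: the auxiliary polynomial.* Put $\mathcal E_k^m=\{F\in\mathcal E_k:\iota F(f)\in p^mB\}$. The map $F\mapsto\bar\beta$ is injective on $\mathcal E_k^m/\mathcal E_k^{m+1}$. By (1) and (3), this quotient has at most $\exp(c_2(k+m)^d)$ elements.

Take $m_0=\lceil k^{1+1/(d+2)}\rceil$. Then
$$\log[\mathcal E_k:\mathcal E_k^{m_0}]=O(m_0^{d+1})=O\big(k^{d+2-1/(d+2)}\big).$$
At least $2^{k^{d+2}/(d+1)!}$ elements of $\mathcal E_k$ have all their coefficients in $[0,2^k]$. For large $k$, two of them are congruent modulo $\mathcal E_k^{m_0}$. Their difference $F\ne0$ has coefficients of absolute value at most $2^k$. By assumption $\iota F(f)\ne0$, so
$$\iota F(f)=p^m\beta,\qquad\bar\beta\ne0,\qquad m\ge m_0.$$

*Step 2: vanishing at torsion points.* Let $\xi\in\Xi_r$ and $\alpha=F(f(\xi))$. By (H4) and the bound on the coefficients of $F$,
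$$h(\alpha)\le c_3kr.$$
By (H3), every conjugate of $\alpha$ over $L$ is a value of $p^m\beta$. So every such conjugate has $p$-adic absolute value at most $p^{-m}$. If $\alpha\ne0$, it follows that
$$h(\alpha)=h(\alpha^{-1})\ge\frac{m\log p}{[L:\mathbb Q]}.$$
Take $r=\lfloor c_4m/k\rfloor$ with $c_4$ small enough. For large $k$ we have $r\ge1$, and the two bounds are incompatible. Thus $\beta$ vanishes whenever all the $1+T_i$ are $p^r$-th roots of unity.

*Step 3: the zero estimate.* The ring $B/((1+T_i)^{p^r}-1)_i$ is finite and flat over $W$, with reduced generic fibre. By Step 2, $\beta$ is zero in this ring. Hence $\bar\beta\in(T_1^{p^r},\dots,T_d^{p^r})$. Now (2) and (3) give
$$p^r\le\operatorname{ord}_y\bar\beta\le c_5m.$$
But $m\ge m_0$ implies $m/k\ge m^{1/(d+3)}$, so $r\ge c_4m^{1/(d+3)}-1$. Since $m\ge k$, this is a contradiction for large $k$. ∎

## 3. Proof of Theorem A for abelian varieties

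### Serre–Tate coordinates

We recall the theory from [Ka, §2]. For $x\in\mathcal A^{\rm ord}(\mathbb F)$, write
$$A_x[p^\infty]=(E'\otimes\mu_{p^\infty})\times(E\otimes\mathbb Q_p/\mathbb Z_p),$$
where $E$ and $E'$ are free $\mathbb Z_p$-modules.

Deformations $A_s$ of $A_x$ correspond to points $s$ of $\operatorname{Hom}(E,E')\otimes\hat{\mathbb G}_m$. The group $A_s[p^\infty]$ is the push-out along $s$ of
$$0\to E\to E[1/p]\to E\otimes\mathbb Q_p/\mathbb Z_p\to0.$$
A homomorphism $\alpha:A_x\to A_{x'}$ lifts to $A_s\to A_{s'}$ if and only if
$$\alpha\circ s=s'\circ\alpha,\tag{4}$$
and the lift is unique. We have $\mathcal A_W^{/x}=N\otimes\hat{\mathbb G}_m$, where $N\subset\operatorname{Hom}(E,E')$ is the submodule of elements symmetric for the polarization.

Let $\tilde A$ be the canonical lift, given by the origin, and let $\tilde x$ be its moduli point. By (4), all endomorphisms of $A_x$ lift to $\tilde A$. So $\tilde A$ has complex multiplication and is defined over $\overline{\mathbb Q}$.

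Put $V=H_1(\tilde A(\mathbb C),\mathbb Q)$ and $\Lambda=T_p\tilde A$. Fixing a generator of $\mathbb Z_p(1)$ gives $\Lambda=E'\oplus E$. It identifies $\mathfrak n=N[1/p]$ with a subspace of $\mathfrak{sp}(V)_{\mathbb Q_p}$ consisting of elements of square zero. Formal subtori, over $\mathbb F$ or over $W$, correspond to subspaces of $\mathfrak n$, which we call their *cocharacter spaces*.

Suppose that $x$ is defined over $\mathbb F_q$. Let $\pi$ denote the $q$-Frobenius endomorphism of $A_x$ and also its lift to $\tilde A$. For a deformation $A_s$ in characteristic $p$, the relative Frobenius $A_s\to A_s^{(q)}$ lifts $\pi$. So (4) shows:
$$\text{the $q$-Frobenius of $\mathcal A_{\mathbb F}$ acts on $\mathcal A_{\mathbb F}^{/x}$ by }s\mapsto\pi s\pi^{-1}.\tag{5}$$

Let $\mathbf T\subset\operatorname{GL}(V)$ be the Mumford–Tate group of $\tilde A$. It is a torus.

**Lemma 3.1.** *Inside $V\otimes\mathbb C=\Lambda\otimes\mathbb C_p$ we have $V^{-1,0}=E'\otimes\mathbb C_p$ and $V^{0,-1}=E\otimes\mathbb C_p$. The torus $\mathbf T$ lies in the Zariski closure of the group generated by $\pi$.*

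*Proof.* Let $v$ be the $p$-adic valuation with $v(q)=1$. The semisimple operator $\pi$ has eigenvalues of valuation $0$ on $E$ and of valuation $1$ on $E'$. As a $\pi$-module, $V^{-1,0}=\operatorname{Lie}\tilde A_{\mathbb C}$ is isomorphic to $E'\otimes\mathbb C_p$. This proves the first assertion.

The Hodge cocharacter $\mu$ therefore acts on the $\lambda$-eigenspace of $\pi$ by $z\mapsto z^{v(\lambda)}$. Any relation $\prod\lambda^{n_\lambda}=1$ implies $\sum n_\lambda v(\lambda)=0$. So $\mu$ factors through the Zariski closure of $\pi^{\mathbb Z}$. That closure is defined over $\mathbb Q$, so it contains $\mathbf T$. ∎

The points of $\mathcal A_W^{/x}$ killed by $p^r$ are indexed by $u\in p^{-r}N/N$. Let $A_u$ be the corresponding lift. By (4), multiplication by $p^r$ on $A_x$ lifts to isogenies $\tilde A\to A_u$ and $A_u\to\tilde A$ of degree $p^{2gr}$. In particular, $A_u$ has complex multiplication and is defined over $\overline{\mathbb Q}$.

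Dividing by $p^r$ gives a quasi-isogeny $\rho_u:\tilde A\to A_u$. It respects polarizations and level structures, because it lifts the identity. The push-out description gives, with the appropriate choice of sign in the indexing,
$$\rho_u^{-1}(T_pA_u)=(1+u)\Lambda.\tag{6}$$
Indeed, $A_u[p^\infty](\mathbb C_p)$ is the quotient of $E'[1/p]\oplus E[1/p]$ by $E'$ and the graph of $u$ on $E$. The lattice (6) determines the moduli point of $A_u$.

### Verification of the hypotheses

Let $Z,x,\mathcal T$ be as in Theorem A, and let $\mathfrak t\subset\mathfrak n$ be the cocharacter space of $\mathcal T$. Put $d=\dim Z$. If $d=0$, take $\tilde Z=\tilde x$. Assume now that $d\ge1$.

Choose an affine open $U=\operatorname{Spec}S\subset\mathcal A$ that contains $x$ and has ordinary special fibre. A basis of characters identifies $\mathcal O(\mathcal T_W)$ with $B$. Let $\iota:S\to B$ be restriction.

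**(H1).** Normalization commutes with completion for varieties. So the normalization of $Z$ has a point $y$ with completion $\mathcal T$. Choose an affine neighbourhood $Y$ of $y$ that is smooth and unramified over $U_{\mathbb F}$. We call $(Y,y)$ a *smooth model* of $\mathcal T$. These data descend to some $\mathbb F_q$, which gives (H1). The $q$-Frobenius then preserves $\mathcal T$. By (5) and Lemma 3.1,
$$\mathfrak t\text{ is stable under conjugation by }\mathbf T(\mathbb Q_p).\tag{7}$$

**(H2).** Let $A$ be the universal abelian scheme. Over $S/p$, the kernel of Frobenius is open and closed in $A[p]$. Since $(S^h,p)$ is a henselian pair, it lifts to an open and closed subscheme $C\subset A[p]_{S^h}$.

An open subscheme of a finite $S^h$-scheme that contains the special fibre is the whole scheme. It follows in turn that $C$ is a subgroup, that its Cartier dual $C^\vee$ is étale, and that the map $C\to C^\vee$ given by the Weil pairing is zero. So $A/C$ inherits a principal polarization and a level structure.

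The classifying map $\operatorname{Spec}S^h\to\mathcal A$ of $A/C$ is the absolute Frobenius modulo $p$. It lands in $U$, since all closed points of $\operatorname{Spec}S^h$ have characteristic $p$. The resulting map $S\to S^h$ extends to a Frobenius lift $\Phi$ of $S^h$.

The Serre–Tate parameter $s$ of $A_B$ has characters of $\mathcal T_W$ as its entries. So $\phi^*A_B$ is the deformation of $A_x^{(p)}$ with parameter $s^p$. The Frobenius $A_x\to A_x^{(p)}$ acts as $1$ on $E$ and as $p$ on $E'$. By (4), it lifts to an isogeny $A_B\to\phi^*A_B$. The kernel is $C_B$, and compatibility with polarizations and level structures can be checked on the closed fibre. Hence $\iota\Phi=\phi\iota$. This is the computation of [Ka, §4.1].

**(H3).** The set $\Xi_r$ consists of the points $A_u$ with $u\in\mathfrak t\cap p^{-r}N$. They are algebraic. By the theory of complex multiplication, there is a number field $L$ over which $\tilde x$ is defined and such that $\operatorname{Gal}(\overline{\mathbb Q}/L)$ acts on $\Lambda$ through $\mathbf T(\mathbb Q_p)$.

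Let $\gamma$ be in this Galois group. By (6), the conjugate of $A_u$ by $\gamma$ corresponds to the lattice
$$\gamma(1+u)\Lambda=(1+\gamma u\gamma^{-1})\Lambda.$$
By (7), and because $\gamma\Lambda=\Lambda$, we have $\gamma u\gamma^{-1}\in\mathfrak t\cap p^{-r}N$. So the conjugate lies in $\Xi_r$.

**(H4).** Let $h_F$ be the stable Faltings height, and let $h_{\mathcal A}\ge0$ be the Weil height for a projective embedding of $\mathcal A_{\mathbb Q}$ by modular forms. We use two results of Faltings [Fa, §§3–4]:

* An isogeny of degree $\delta$ raises $h_F$ by at most $\frac12\log\delta$.
* One has $h_{\mathcal A}=O(1+\max(0,h_F))$.

Since $A_u$ is isogenous to $\tilde A$ by an isogeny of degree $p^{2gr}$, we get $h_{\mathcal A}=O(r)$ on $\Xi_r$. Any $s\in S$ is locally on $U_{\mathbb Q}$ a quotient of homogeneous forms. So $h(s(\xi))=O(1+h_{\mathcal A}(\xi))=O(r)$.

### Conclusion

Let $\tilde Z\subset\mathcal A_{\overline{\mathbb Q}}$ be the Zariski closure of $\bigcup_r\Xi_r$. By Theorem 2.1, $\dim\tilde Z\le d$.

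A power series over a finite extension of $W$ that vanishes at all torsion points is zero, by the argument of Step 3 above. So the ideal of $\tilde Z$ in $S\otimes\overline{\mathbb Q}$ is the kernel of
$$S\otimes\overline{\mathbb Q}\to\mathbb C_p[[T_1,\dots,T_d]].$$
Thus $\tilde Z$ is irreducible, and its integral model contains $\mathcal T_W$ after extension of scalars.

The reduction of $\tilde Z$ therefore contains $\mathcal T$, and hence contains $Z$. By flatness it has pure dimension $\dim\tilde Z\le d$. So $\dim\tilde Z=d$, and $Z$ is a component of its ordinary part.

Finally, $\tilde Z$ contains a Zariski dense set of CM points. It is special by the André–Oort theorem for $\mathcal A$ [Ts]. One may use Moonen's theorem [Mo, Theorem 4.5] instead, because $\mathcal T_W$ is a branch of the integral model. ∎

## 4. Proof of Theorem A for 1-motives

Fix $a,b\ge0$. Let $\mathcal M$ be the scheme over $\mathcal A$ that classifies 1-motives $M=[\mathbb Z^a\to G]$, where $G$ is an extension of the universal abelian scheme $A$ by $\mathbb G_m^b$. It is the fibre product of $ab$ Poincaré $\mathbb G_m$-torsors over $A^a\times(A^\vee)^b$.

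The components of $\mathcal M_{\mathbb C}$ are connected mixed Shimura varieties, so they have special subvarieties. A point is special when its Mumford–Tate group is a torus. Let $\mathcal M^{\rm ord}$ be the preimage of $\mathcal A^{\rm ord}$, and define its special subvarieties by reduction, as before. We follow §3, with the changes listed below.

**Coordinates.** By the main theorem of [BM], deforming a 1-motive over an artinian local ring with residue field $\mathbb F$ is equivalent to deforming its $p$-divisible group. Define $E,E'$ using $M_x[p^\infty]$. Then the push-out description and (4) hold; see [BM, §4.4]. We have $\mathcal M_W^{/x}=N\otimes\hat{\mathbb G}_m$, where $N\subset\operatorname{Hom}(E,E')$ consists of the elements that induce a symmetric element on the abelian part.

Compatible morphisms over the artinian quotients of a complete local ring algebraize. Indeed, they do so on the weight-graded pieces, and the remaining conditions are equalities of sections.

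**Canonical lifts.** The Frobenius $\pi$ lifts to the canonical lift $\tilde M$. Its eigenvalues on the three weight-graded pieces have complex absolute values $1$, $q^{1/2}$ and $q$. So polynomials in $\pi$ split $\tilde M$, up to isogeny, as the sum of $\mathbb Z^a$, $\tilde A$ and $\mathbb G_m^b$.

Its Mumford–Tate group is therefore a torus, and an open subgroup of the Galois group acts on $T_p\tilde M$ through this torus. Lemma 3.1 holds, with $\operatorname{Lie}\tilde G$ in place of $\operatorname{Lie}\tilde A$. The quasi-isogenies $\rho_u$ are the identity on $\mathbb Z^a$ and on $\mathbb G_m^b$, so (6) again determines the moduli point. The proofs of (H1) and (H3) now apply unchanged.

**(H2).** Lift the kernel of Frobenius to an open and closed subgroup $C\subset G[p]_{S^h}$. Define $\Phi$ by the 1-motive $[\mathbb Z^a\to G/C]$, identifying $\mathbb G_m^b/\mu_p^b$ with $\mathbb G_m^b$ by the $p$-th power map. The computation with (4) is the same.

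**(H4).** Let $\theta_n:\mathcal M_{\mathbb Q}\to\mathcal M_{\mathbb Q}$ be pull-back along $n$ on $\mathbb Z^a$, followed by push-out along $n$ on $\mathbb G_m^b$. These are commuting finite maps over $\mathcal A_{\mathbb Q}$ that fix the split 1-motives. Each $M_u$ is isogenous to a split 1-motive, so $\theta_n(M_u)$ is split for some $n$. Hence $M_u$ is preperiodic for $\theta_2$.

Compactify each Poincaré torsor to a $\mathbb P^1$-bundle. The map $\theta_2$ extends. It is multiplication by $2$ on $A^a\times(A^\vee)^b$ and the fourth power map on the fibres. Let $\mathcal L$ be the line bundle of the boundary divisor, twisted by a high power of a symmetric, rigidified, relatively ample bundle on $A^a\times(A^\vee)^b$. Then $\mathcal L$ is ample relative to $\mathcal A_{\mathbb Q}$, and $\theta_2^*\mathcal L\cong\mathcal L^{4}$.

By [CS, Theorem 3.1], the canonical height of $(\theta_2,\mathcal L)$ differs from a Weil height for $\mathcal L$ by $O(1+h_{\mathcal A})$. The canonical height vanishes at preperiodic points. So the points of $\Xi_r$ have height $O(1+h_{\mathcal A})=O(r)$.

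**Conclusion.** The last part of §3 now applies. We use the André–Oort theorem for mixed Shimura varieties over $\mathcal A$, which follows from Gao's work [Ga] and Tsimerman's bound for Galois orbits [Ts]. ∎

## 5. Zariski closures of formal subtori

We return to $\mathcal A$ and write the group law additively. We use Chai's rigidity theorem [Ch2] in the following form: *a reduced irreducible closed formal subscheme of a formal torus over $\mathbb F$ that is stable under an open subgroup of $\mathbb Z_p^\times$ is a formal subtorus.* The idea of combining it with Hecke correspondences that fix a point is also Chai's.

### Proof of Theorem B

Consider the reduced intersection $\bigcap_{a\in\mathbb Z_p^\times}aZ^{/x}$. It contains every subtorus of $Z^{/x}$. By rigidity, its finitely many irreducible components are subtori. Replace $\mathcal T$ by a component containing it. This does not change $Z$.

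Choose $\mathbb F_q$ over which $Z$ and $x$ are defined. The Frobenius (5) commutes with $\mathbb Z_p^\times$, so it permutes these components. After enlarging $q$, it preserves $\mathcal T$. By Lemma 3.1, $\mathbf T$ preserves the cocharacter space of $\mathcal T$.

Let $O^h$ be the henselization of $\mathcal A_{\mathbb F}$ at $x$, and let $\mathfrak p$ be the kernel of $O^h\to\mathcal O(\mathcal T)$. This prime lies over the generic point of $Z$. The completion of the excellent henselian domain $O^h/\mathfrak p$ is a domain. It therefore defines a branch $\mathcal Z\supset\mathcal T$ of $Z$.

Let $t\in\mathbf T(\mathbb Q)$ satisfy $t\Lambda=\Lambda$. Then $t$ is a prime-to-$p$ self-quasi-isogeny of $A_x$ that preserves the polarization up to a scalar. The associated Hecke correspondence is étale, so it induces an automorphism of $O^h$. By (4), this automorphism acts on the completion by $s\mapsto tst^{-1}$. It preserves $\mathcal T$, hence $\mathfrak p$, hence $\mathcal Z$.

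Tori are unirational, so the closure of the group of such $t$ is open in $\mathbf T(\mathbb Q_p)$. This closure preserves $\mathcal Z$ by continuity. By Lemma 3.1, the cocharacter $\mu$ is defined over $\mathbb Q_p$, and $\mu(a)$ acts on $\mathfrak n$ as multiplication by $a$. So $\mathcal Z$ is stable under an open subgroup of $\mathbb Z_p^\times$. By rigidity it is a subtorus, and Theorem A applies. ∎

### The algebraic subtori

Call a subtorus of $\mathcal A_{\mathbb F}^{/x}$ *algebraic* if it is a branch of a subvariety. Call $\mathfrak h\subset\mathfrak{sp}(V)$ a *Hodge subalgebra* if it is a rational Lie subalgebra and a sub-Hodge structure. Let $\mathcal T_{\mathfrak h}$ be the subtorus with cocharacter space $\mathfrak n\cap\mathfrak h_{\mathbb Q_p}$. By Lemma 3.1,
$$(\mathfrak n\cap\mathfrak h_{\mathbb Q_p})\otimes\mathbb C_p=\mathfrak h^{-1,1}.\tag{8}$$

**Proposition 5.1.** *The algebraic subtori are exactly the $\mathcal T_{\mathfrak h}$.*

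*Proof.* A Hodge subalgebra is stable under a Cartan involution, so it is reductive. Its centre has type $(0,0)$, because $[u,\bar u]\ne0$ for $0\ne u\in\mathfrak{sp}(V)^{-1,1}$. Removing the rational ideals of type $(0,0)$ does not change $\mathcal T_{\mathfrak h}$. So we may assume that $\mathfrak h=\operatorname{Lie}H$, with $H$ connected, semisimple and without compact $\mathbb Q$-factors.

The image of the orbit $H(\mathbb R)^+\tilde x$ in $\mathcal A(\mathbb C)$ is a special subvariety $\tilde Z_{\mathfrak h}$ of dimension $\dim\mathfrak h^{-1,1}$. Every analytic branch at $\tilde x$ of a special subvariety arises in this way.

Let $u\in\mathfrak n\cap\mathfrak h_{\mathbb Q_p}$. The element $1+u=\exp u$ lifts to the simply connected cover $H^{\rm sc}(\mathbb Q_p)$. By strong approximation, some $\gamma\in H^{\rm sc}(\mathbb Q)$ satisfies $\gamma\Lambda=(1+u)\Lambda$ and preserves the prime-to-$p$ Tate module and the level structure. By (6), $A_u$ is the image of $\gamma^{-1}\tilde x$, so it lies on $\tilde Z_{\mathfrak h}$. As at the end of §3, the reduction of $\tilde Z_{\mathfrak h}$ contains $\mathcal T_{\mathfrak h}$. The two have the same dimension by (8), so $\mathcal T_{\mathfrak h}$ is algebraic.

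Conversely, let $\mathcal T$ be algebraic, and let $\tilde Z$ be given by Theorem A. The branches of $\tilde Z$ at $\tilde x$ come from Hodge subalgebras $\mathfrak h_1,\dots,\mathfrak h_n$. The spaces $\mathfrak h_i^{-1,1}$ are distinct, since a totally geodesic germ is determined by its tangent space.

By (8), the lifts of the $\mathcal T_{\mathfrak h_i}$ have distinct tangent spaces at $\tilde x$. They lie in $\tilde Z$, so they account for all $n$ formal branches of $\tilde Z$ at $\tilde x$. The lift of $\mathcal T$ also gives such a branch. Comparing tangent spaces gives $\mathcal T=\mathcal T_{\mathfrak h_i}$ for some $i$. ∎

The same statements and proofs apply to products of copies of $\mathcal A$.

## 6. Mumford–Tate and André–Oort

From now on $p>2$.

### Proof of Corollary C

Let $\mathcal T_{f,x}$ be the smallest formal subtorus through which the completion of $f$ at $x$ factors. Jiang [J2, Theorem 1.7(1)] proves that the Mumford–Tate conjecture holds for $f$ if and only if $\mathcal T_{f,x}$ is a branch of a special subvariety. The first assertion now follows from Theorem A and Noot's theorem.

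Let $g=4$. We may replace $f$ by the inclusion of the smooth locus of the closure of its image. By [J2, Theorem 1.10(3)], one case remains. In it, the derived connected $p$-adic monodromy group acts, over $\overline{\mathbb Q}_p$, as the tensor product of the three standard representations of $\operatorname{SL}_2^3$.

The slope cocharacter has only two weights, so it is non-central in at most one factor. Hence the parabolic subgroup stabilizing the slope filtration has unipotent radical of dimension at most one. This dimension equals $\dim\mathcal T_{f,x}$, by Chai's monodromy theorem and the parabolicity theorem ([Ch1, §§3–4] and [D2]; see [J1, §1.3]). As $f$ is not constant, its image is a Tate-linear curve, and the first assertion applies. ∎

### Global coordinates and part 1 of Theorem D

We use the global form of Serre–Tate coordinates [Ch1, §§2 and 5]. The lattices $N$ form a lisse sheaf $\mathcal N$ on $\mathcal A^{\rm ord}$. The Baer difference of connected–étale extensions identifies the completion of $\mathcal A^{\rm ord}\times\mathcal A^{\rm ord}$ along the diagonal with $\mathcal N\otimes\hat{\mathbb G}_m$, over the first factor. Near $(x,x)$ the identification is $(s,s')\mapsto(s,s'-s)$. The use of this family for André–Oort questions follows [J1].

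For $X$ unramified over $\mathcal A^{\rm ord}$, let $\mathcal D\subset\mathcal N|_X\otimes\hat{\mathbb G}_m$ be the completion of $X\times X$ along the diagonal. Its fibre at $x$ is $X^{/x}$.

Now let $X$ be a subvariety. By Theorem B and Noot's theorem, $x\in X_e$ if and only if $X^{/x}$ contains a subtorus of dimension $e$.

Let $\mathrm{Gr}_r\to X$ be the finite étale scheme of rank $e$ direct summands $J\subset\mathcal N/p^r$. The condition $J\otimes\mu_{p^r}\subset\mathcal D$ defines a closed subscheme $C_r\subset\mathrm{Gr}_r$. An inverse limit of non-empty finite sets is non-empty, so $X_e$ is the intersection of the images of the $C_r$. These images are closed. This proves part 1. ∎

### Three auxiliary results

**Lemma 6.1.** *Let $X$ be smooth and unramified over $\mathcal A^{\rm ord}$. Let $(Y,y)\to(X,x)$ be a pointed map with $Y$ smooth and connected. If $X^{/x}$ is stable under translation by $Y^{/y}$, then it is stable under the monodromy action of $\pi_1(Y,y)$ on $N$.*

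*Proof.* The intersection $\mathcal D_r=\mathcal D\cap(\mathcal N\otimes\mu_{p^r})$ is the $r$-th Frobenius neighbourhood of the diagonal. So it is finite and flat over $X$. Pull it back to a pointed connected étale cover of $Y$ that trivializes $\mathcal N/p^r$.

By hypothesis, $\mathcal D_r$ equals the constant subscheme with fibre $\mathcal D_{r,x}$ over the completed local ring at the base point. By flatness, the two are equal over the whole cover. Their fibres at the other points above $y$ show that $\mathcal D_{r,x}$ is stable under monodromy. This holds for every $r$. ∎

The next lemma adapts an argument of [Ch2].

**Lemma 6.2.** *Let $\mathcal X\subset N\otimes\hat{\mathbb G}_m$ be a smooth closed formal subscheme over $\mathbb F$, and let $\eta\in\operatorname{End}(N)$. If $\exp(p^n\eta)$ preserves $\mathcal X$ for all large $n$, then $\mathcal X+\eta\mathcal X\subset\mathcal X$.*

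*Proof.* Write $\mathcal X=\operatorname{Spf}\mathbb F[[s]]$ for a tuple of variables $s$, and let $a(s)$ be the tautological point. Let $F$ vanish on $\mathcal X$, and suppose that
$$G(s,s')=F\big(a(s)+\eta a(s')\big)\ne0.$$
Let $j$ be the order of $G$ in $s'$. Let $i$ be minimal such that $G$ has a non-zero part $G_{ij}$ of bidegree $(i,j)$.

Multiplication by $p^n$ raises the standard coordinates of the torus to the power $p^n$. Choose $n$ so that $p^n>i$ and the coefficients of $a(s)$ up to degree $j$ lie in $\mathbb F_{p^n}$. Then
$$F\big(a(s)+p^n\eta a(s)\big)\equiv G(s,s^{p^n})$$
modulo terms of degree $\ge(j+1)p^n$. The lowest-order part of the right side is $G_{ij}(s,s^{p^n})\ne0$, of degree $i+jp^n$.

On the other hand, $1+p^n\eta\equiv\exp(p^n\eta)$ modulo $p^{2n-1}$. So the left side has order at least $p^{2n-1}$. This is a contradiction for large $n$. ∎

Let $\mathfrak h_1=\operatorname{Lie}H$ be a Hodge subalgebra, with $H$ connected, semisimple and without compact $\mathbb Q$-factors. Let $\mathfrak h_2$ be its centralizer in $\mathfrak{sp}(V)$, and put $\mathcal T_i=\mathcal T_{\mathfrak h_i}$. The graph of addition
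$$\mathcal G=\{(a,b,a+b):a\in\mathcal T_1,\ b\in\mathcal T_2\}$$
is an algebraic subtorus for $\mathcal A^3$. This follows from Proposition 5.1, applied to the Hodge subalgebra $\{(a,b,a+b):a\in\mathfrak h_1,\ b\in\mathfrak h_2\}$.

**Proposition 6.3.** *Let $(Y,y)$ be a smooth model of $\mathcal T_1$ over $\mathbb F$, and let $\Gamma\subset\operatorname{GL}(N)$ be the image of $\pi_1(Y,y)$. Then $\mathfrak n$ is a semisimple $\operatorname{Lie}\Gamma$-module, and its space of invariants is $\mathfrak n\cap\mathfrak h_{2,\mathbb Q_p}$.*

*Proof.* *Step 1: one inclusion.* In a smooth model of $\mathcal G$, the fibre over $x$ of the second projection has completion $\{(a,0,a)\}$. So it is étale over $Y$ near the base point. By Lemma 6.1, $\mathcal G$ is stable under $(\gamma,1,\gamma)$ for all $\gamma$ in an open subgroup of $\Gamma$. Applying this to $(0,b,b)$ shows that $\gamma$ fixes $\mathcal T_2$. So the invariants contain $\mathfrak n\cap\mathfrak h_{2,\mathbb Q_p}$.

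*Step 2: $\ell$-adic monodromy.* Let $G_\ell$ be the connected geometric monodromy group of $Y$ on $V_\ell A_x=V\otimes\mathbb Q_\ell$. We claim that $G_\ell=H_{\mathbb Q_\ell}$.

Let $\mathcal Y$ be the normalized integral model of $\tilde Z_{\mathfrak h_1}$ over a finite extension of $W$. It has a point whose completion is the lift of $\mathcal T_1$. Near that point its special fibre is $Y$. Since $\mathcal Y$ is normal and has the canonical lift as a section, $\pi_1(\mathcal Y_{\mathbb C})\to\pi_1(\mathcal Y)$ is surjective. The connected monodromy group of $\mathcal Y_{\mathbb C}$ at this section is $H$. Hence $G_\ell\subset H_{\mathbb Q_\ell}$.

The group $G_\ell$ is the derived group of the connected arithmetic monodromy group. The group $H$ is the derived generic Mumford–Tate group of $\tilde Z_{\mathfrak h_1}$. By Corollary C they have the same dimension, which proves the claim.

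*Step 3: crystalline monodromy.* Pass to a finite étale cover of $Y$ so that the monodromy groups are connected, and choose a model over a finite field. Let $G$ be the geometric monodromy group of the overconvergent $F$-isocrystal of $A_Y$. It is semisimple [D1]. Let $\mathfrak s$ be the crystalline realization of $\mathfrak{sp}(V)$ at $y$.

Frobenius has the same eigenvalues on $\mathfrak s^G$ as on $\mathfrak{sp}(V)_{\mathbb Q_\ell}^{G_\ell}=\mathfrak h_{2,\mathbb Q_\ell}$. Indeed, the two coefficient objects are pure and have the same $L$-function, whose poles of top weight determine these eigenvalues; see [D1]. So the part of slope $-1$ of $\mathfrak s^G$ has dimension $\dim\mathfrak h_2^{-1,1}$.

D'Addezio's parabolicity theorem [D2, Theorem 1.1.1] says that the monodromy group of the underlying convergent isocrystal is the parabolic subgroup $Q\subset G$ stabilizing the slope filtration. Let $\mathfrak s_{-1}\subset\mathfrak s$ be the lowest step of that filtration. By Crew's description of unit-root $F$-isocrystals [Cr], after extension of scalars, the Zariski closure of $\Gamma$ acting on $\mathfrak n$ is the image of $Q$ acting on $\mathfrak s_{-1}$.

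The unipotent radical of $Q$ acts trivially on $\mathfrak s_{-1}$. This gives semisimplicity. A vector fixed by a parabolic subgroup is fixed by $G$. So the invariants have dimension at most $\dim\mathfrak h_2^{-1,1}$. By (8) and Step 1, this completes the proof. ∎

### Proof of part 2 of Theorem D

*Step 1: a torus of translations.* By part 1, there is a largest $e\ge1$ with $X_e=X(\mathbb F)$. Choose a smooth point $x\notin X_{e+1}$, and put $\mathcal X=X^{/x}$.

Each $C_r$ surjects onto $X$. So, over the smooth locus of $X$, it contains a connected component of $\mathrm{Gr}_r$. The unions of the components contained in the $C_r$ form an inverse system of non-empty finite étale covers. A compatible system of points above $x$ defines a subtorus $\mathcal T_1$ of dimension $e$. Pulling back to $\hat{\mathcal O}_{X,x}$ and using the formula $(s,s')\mapsto(s,s'-s)$, we obtain
$$\mathcal X+\mathcal T_1\subset\mathcal X.$$

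If $\mathcal T'\subset\mathcal X$ is a subtorus, then so is $\mathcal T'+\mathcal T_1$. Since $x\notin X_{e+1}$, we get $\mathcal T'\subset\mathcal T_1$. Thus $\mathcal T_1$ is the largest subtorus of $\mathcal X$. Its Zariski closure lies in $X$, so Theorem B shows that $\mathcal T_1$ is algebraic. By Proposition 5.1, $\mathcal T_1=\mathcal T_{\mathfrak h_1}$ with $\mathfrak h_1$ as in Proposition 6.3. We use the notation of that proposition.

*Step 2: the ambient product.* By Lemma 6.1, $\Gamma$ preserves $\mathcal X$. Hence it preserves $\mathcal T_1$ and its cocharacter space $\mathfrak t_1$.

Let $\eta\in\operatorname{Lie}\Gamma\cap\operatorname{End}(N)$. By Lemma 6.2, $\eta\mathcal X$ lies in the formal group of translations that preserve $\mathcal X$. The reduced part of that group is a subtorus of $\mathcal X$, so $\eta\mathcal X\subset\mathcal T_1$. As $\mathcal X$ is reduced, it lies in the subtorus with cocharacter space
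$$\{u\in\mathfrak n:(\operatorname{Lie}\Gamma)u\subset\mathfrak t_1\}.$$
By Proposition 6.3, this space is $\mathfrak t_1\oplus(\mathfrak n\cap\mathfrak h_{2,\mathbb Q_p})$. Therefore
$$\mathcal X\subset\mathcal T_3:=\mathcal T_1+\mathcal T_2=\mathcal T_{\mathfrak h_1\oplus\mathfrak h_2}.$$

*Step 3: the decomposition.* Let $Z_1,Z_2,Z_3$ and $\Sigma$ be the Zariski closures of $\mathcal T_1,\mathcal T_2,\mathcal T_3$ and $\mathcal G$. They are special, and they have the same dimensions as these tori. So $\Sigma$ is dominant and generically finite over $Z_1\times Z_2$ and over $Z_3$.

Addition $\mathcal G\cong\mathcal T_1\times\mathcal T_2\to\mathcal T_3$ is an isogeny, so it is a finite homeomorphism on spectra. The reduced preimage of $\mathcal X$ is therefore irreducible of dimension $\dim X$. It equals $\mathcal T_1\times\mathcal X'$, where $\mathcal X'=(\mathcal X\cap\mathcal T_2)_{\rm red}$.

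Pull $X$ back to smooth models of $\mathcal T_2$ and of $\mathcal G$, using the third projection in the second case. This exhibits $\mathcal X'$ and $\mathcal T_1\times\mathcal X'$ as completions of algebraic varieties. So their Zariski closures $X'\subset Z_2$ and $\Sigma'\subset\Sigma$ have dimensions $\dim X-e$ and $\dim X$. The projections of $\Sigma'$ are dense in $Z_1\times X'$ and in $X$. All three varieties have the same dimension, so both projections are generically finite. ∎
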